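\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lm}[1]{[\![#1]\!]}

\title[Eigenfunctions of Sinai Billiards]{Delocalization and Entropy Estimates for Eigenfunctions of Sinai Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Dirichlet or Neumann eigenfunctions of a planar Sinai billiard with finite horizon cannot concentrate on a thin set of rays. Every semiclassical measure has entropy bounded below by a positive constant, and a fixed fraction of its mass lies off the union of all periodic orbits. This is the analogue for dispersing billiards of Anantharaman's theorem on negatively curved manifolds. No assumption is made on the grazing rays. The proof measures amplitudes along divergent wave fronts in a Sobolev space of small positive order, on which diffraction acts boundedly, and replaces the long time Egorov theorem by interpolation in a damping parameter.
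\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a flat torus $\RR^2/\Gamma$ from which the interiors of finitely many disjoint convex obstacles have been removed. The obstacles have $C^\infty$ boundaries of positive curvature, so that $\partial M$ is strictly concave. We assume that the \emph{horizon is finite}: for some $L$, every segment of length $L$ meets the interior of an obstacle. Let $\Delta$ be the nonnegative Dirichlet or Neumann Laplacian on $M$. We are concerned with sequences in its domain which satisfy
\begin{equation}\label{quasi}
\|u_j\|_{L^2(M)}=1,\qquad \|(\Delta-\lambda_j^2)u_j\|_{L^2(M)}=o\Big(\frac{\lambda_j}{\log\lambda_j}\Big),\qquad \lambda_j\to\infty,
\end{equation}
and above all with eigenfunctions. A \emph{semiclassical measure} is a measure $\mu$ such that, for some such sequence,
\[
\langle a(x,\lambda_j^{-1}D)u_j,u_j\rangle\to\int a\,d\mu
\]
for every $a\in C_c^\infty$ supported over the interior of $M$.

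Blair \cite[\S4.1]{Blair} proved that for both boundary conditions, a function $u$ spectrally localized to frequencies comparable to $\lambda$ satisfies
\begin{equation}\label{collar}
\|u\|_{L^2(\{\operatorname{dist}(x,\partial M)\le t\})}\lesssim t^{\frac14}\big(\|u\|_{L^2}+\lambda^{-1}\|(\Delta-\lambda^2)u\|_{L^2}\big),\qquad \lambda^{-\frac23}\le t\le1.
\end{equation}
Hence no mass collects at the boundary, and $\mu$ is a probability measure on $S^*M$. It is invariant under the billiard flow, in which tangent rays continue straight (see \S\ref{ss:entropy}). Estimates such as \eqref{collar}, and the Strichartz and spectral cluster bounds which accompany them in \cite{Blair}, use one encounter with the boundary. They leave open whether a sequence of eigenfunctions can live on a single periodic orbit, a question which turns on the effect of many encounters.

The billiard flow on $M$ is ergodic \cite{Sinai}. By the quantum ergodicity theorems of G\'erard and Leichtnam \cite{GL} and Zelditch and Zworski \cite{ZZ}, almost all eigenfunctions in a basis therefore equidistribute. This says nothing about exceptional sequences. For a hyperbolic orbit with transversal reflections, the methods of Burq and Zworski \cite{BZ} and Christianson \cite{Chr} give mass $\gtrsim1/\log\lambda$ away from the orbit. Such a bound disappears in the limit, and it cannot be improved by arguments local to the orbit \cite{CdVP}.

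On closed manifolds of negative curvature, Anantharaman \cite{An} proved that semiclassical measures have positive entropy, which excludes concentration on closed geodesics. Explicit bounds are due to Anantharaman and Nonnenmacher \cite{AN} and Rivi\`ere \cite{Ri}. On surfaces the measures have full support, by work of Dyatlov and Jin \cite{DJ} and Dyatlov, Jin, and Nonnenmacher \cite{DJN}. These proofs follow waves for times of order $\log\lambda$ along a smooth flow. The flow on $M$ has unbounded derivatives near grazing rays, and waves diffract there. In scattering by several obstacles this difficulty is usually removed by Ikawa's no-eclipse condition \cite{Ik,NZ,Va}, but no such condition is possible in a closed billiard. To our knowledge, even concentration on one periodic orbit of $M$ has not been excluded before.

An \emph{$\veps$-tube} is the $\veps$-neighborhood in $(\RR^2/\Gamma)\times S^1$ of a set $\{(x+t\omega,\omega):0\le t\le1\}$.

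\begin{theorem}[Delocalization]\label{thm:tubes}
There are $\gamma,c>0$, depending only on $M$, with the following property. If $\veps>0$ is sufficiently small and $Z$ is a union of at most $\veps^{-\gamma}$ $\veps$-tubes, then every semiclassical measure satisfies $\mu(Z)\le1-c$.
\end{theorem}

\begin{theorem}[Positive entropy]\label{thm:entropy}
There is $c>0$, depending only on $M$, such that every semiclassical measure has Kolmogorov--Sinai entropy at least $c$ for the billiard flow, and gives mass at most $1-c$ to the union of all periodic orbits.
\end{theorem}

We also obtain an observability estimate with no logarithmic loss in the observation term.

\begin{theorem}[Observability]\label{thm:obs}
Let $U\subset M$ be open. Suppose that the union in $S^*M$ of the orbits which never pass over $U$ has lower box dimension less than $1+\gamma$, as is the case if it consists of finitely many periodic orbits. Then for large $\lambda$ and all $u$ in the domain of $\Delta$,
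\[
\|u\|_{L^2(M)}\le C\|u\|_{L^2(U)}+C\,\frac{\log\lambda}{\lambda}\,\|(\Delta-\lambda^2)u\|_{L^2(M)}.
\]
\end{theorem}

\begin{remark}
The orbits and measures in these theorems may involve tangential collisions. The constants $\gamma$ and $c$ are small. We do not obtain the half-delocalization of \cite{AN,Ri} or full support, and we do not treat infinite horizon or higher dimensions.
\end{remark}

\subsection{Estimates for a return operator}
We encode a solution of \eqref{quasi} by an almost fixed vector of an operator $G$ which carries waves from one collision to the next. Reductions of this type go back to Berry \cite{Berry} and Bogomolny \cite{Bog}, and were made rigorous for open systems in \cite{NSZ}. As in \cite{An,NZ}, we then decompose into Lagrangian states on divergent fronts. A shadow boundary cuts the amplitude of such a state sharply, so we measure amplitudes in $\dot H^s$ with $s>0$ small. This choice is borrowed from the theory of transfer operators for piecewise hyperbolic maps \cite{BG,DZ}. A cut costs a factor $1+O(s^2)$, whereas a reflection gains a factor $1-cs$. Reflections near grazing are treated by a dyadic decomposition in the angle, in the manner of \cite{SS,Blair}, and these gain a power of the angle.

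It follows that $G^n$ contracts states which start in a small set. To use this, we damp the complement of the set by a complex factor $\zeta$. The damped operator is essentially a contraction on $L^2$ for $|\zeta|\le1$, and its powers decay for small $|\zeta|$. The three circles theorem then gives decay for $\zeta$ close to $1$, where the damped operator can be compared with $G^n$ on the fixed vector.

\subsection{Organization of the paper}
In \S\ref{sec:return} we study the scattering matrix of one obstacle near grazing and construct $G$. The main estimates are Propositions \ref{prop:crude} and \ref{prop:decay} in \S\ref{sec:fronts}. The three theorems are deduced in \S\ref{sec:proofs}.

\section{Reduction to a return operator}\label{sec:return}
Set $h=\lambda^{-1}$. A vector or operator is \emph{negligible} if its $L^2$ norm is $O(h^\infty)$, and $\Op$ denotes semiclassical Weyl quantization. We use the standard calculus of semiclassical pseudodifferential and Fourier integral operators \cite{Zw}, which is uniform over bounded families of symbols and nondegenerate phases. Unimodular constants in Fourier integral operators are ignored. Norms without subscripts are $L^2$ norms.

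\subsection{Lines and densities}
We lift everything to the plane, where the obstacles form a $\Gamma$-periodic family. Let $O^t$ denote the closed $t$-neighborhood of an obstacle $O$, and fix $\eta>0$ so that the sets $O^{3\eta}$ are disjoint.

Put $\omega(\vp)=(\cos\vp,\sin\vp)$. We identify $(\vp,p)\in T^*S^1$ with the oriented line $\{t\omega(\vp)-p\,\omega'(\vp):t\in\RR\}$. The free wave with \emph{density} $g\in L^2(S^1)$ is
\[
Eg(x)=\Big(\frac\lambda{2\pi}\Big)^{\frac12}\int e^{i\lambda x\cdot\omega(\vp)}g(\vp)\,d\vp,
\]
and it is carried by the lines in the wave front set of $g$. For $u$ as in \eqref{quasi}, set
\[
\mathcal E=h\|(\Delta-\lambda^2)u\|+h^{\frac25}=o(1/\log\lambda).
\]
We use interior propagation of singularities in the following form. Microlocally near a compact segment which misses the obstacles, $u=Eg+O(\mathcal E)$ with $\|g\|\lesssim1$. Near the corresponding line, $g$ is determined up to $O(\mathcal E)$ by $u$ near any one point of the segment. Along the segment, $\mu$ is a constant multiple of the product of $dt$ with the defect measure of $g$.

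\subsection{The scattering matrix near grazing}
Fix one obstacle $O$. The lines which meet it are those with $p_-(\vp)\le p\le p_+(\vp)$. Define
\[
d_\pm=\pm(p_\pm(\vp)-p),\qquad d=\min(d_+,d_-),\qquad D_\pm=\pm(p_\pm(\vp)-hD_\vp).
\]
We call $d$ the \emph{depth} of the line in $O$, and the curves $d_\pm=0$ the \emph{edges}. The operators $D_\pm$ are self-adjoint, and their functions become Fourier multipliers after conjugation by $\exp(i\lambda\int p_\pm)$. Reflection in $O$ defines a symplectic map $\kappa$ of $\{d>0\}$.

For each density $g$ there is a unique solution $e_g$ of the Helmholtz equation outside $O$ which satisfies the boundary condition and for which $e_g-Eg$ is outgoing. The scattering matrix $S=S_O$ is the unitary operator for which $e_g-ESg$ is incoming. The nontrapping resolvent estimate \cite{MS,Vai} states that the outgoing resolvent, cut off to a bounded set, has norm $O(\lambda^{-1})$. It implies
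\begin{equation}\label{nontrap}
\|e_g\|_{L^2(B\setminus O)}\lesssim_B\|g\|\qquad\text{for every ball }B.
\end{equation}
We will resolve depths only down to $\delta_*=h^{3/5}$. This is finer than the Fresnel scale $h^{1/2}$ but coarser than the Airy scale $h^{2/3}$, and both facts are used.

\begin{proposition}\label{prop:S}
\begin{enumerate}
\item The operators $(S-1)1_{(-\infty,-\delta_*]}(D_\pm)$ are negligible.
\item On compact subsets of $\{d>0\}$, $S$ is a Fourier integral operator associated with $\kappa$. This holds uniformly near the edges in the following sense. Let $\delta_*\lesssim\theta^2\ll1$ and introduce
\[
\vp=\vp_0+\theta\Phi,\qquad d_\pm=\theta^2z,\qquad \tilde h=h\theta^{-3}\lesssim h^{\frac1{10}}.
\]
If $B$ is the $\tilde h$-quantization of a symbol in a bounded subset of $C_c^\infty(\RR_\Phi\times(0,\infty)_z)$, then up to a negligible error $SB$ belongs to a bounded family of $\tilde h$-Fourier integral operators associated with the rescaled maps $\kappa$.
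\item Let $\delta_*\le\delta\ll1$, and let $g$ have spectrum in $[-\delta,\delta]$ for $D_+$ or for $D_-$. Then $Sg=g_++g_-$ up to a negligible error, where $\|g_\pm\|\lesssim\|g\|$ and $g_\pm$ has $D_\pm$-spectrum in $[-C\delta,C\delta]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat the edge $d_+=0$, the other being symmetric.

(1) Consider the eigenfunction $g=\exp(i\lambda\int(p_++\delta))$ of $D_+$, with eigenvalue $-\delta\le-\delta_*$. For $x\in O$, the phase of $Eg(x)$ has derivative $w=x\cdot\omega'+p_++\delta$. Since $w-\delta$ is nonnegative with bounded derivatives, $|w'|\lesssim w^{1/2}$. Each integration by parts therefore gains $h\delta^{-3/2}\le h^{1/10}$ if $\delta\le1$, and $h/\delta$ otherwise. So the traces of $Eg$ on $\partial O$ are negligible. By \eqref{nontrap} and Green's formula, so is $Sg-g$, and the bounds are summable over the eigenfunctions.

(2) Choose coordinates so that $\vp_0=0$ and, near the origin, $O$ lies above the graph $x_2=x_1^2/(2r)+O(x_1^3)$. Put $x=(\theta y_1,\theta^2y_2)$. With errors measured in $C^\infty$ on compact sets,
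\[
\lambda x\cdot\omega=\lambda\theta y_1+\tilde h^{-1}\big(y_2\Phi-\tfrac12y_1\Phi^2+O(\theta^2)\big),\qquad \partial O=\Big\{y_2=\frac{y_1^2}{2r}+O(\theta)\Big\}.
\]
The line $(\Phi,z)$ enters and leaves $O$ at $y_1=r\Phi\mp\sqrt{2rz}+O(\theta)$, and
\begin{equation}\label{kappa}
\kappa(\Phi,z)=\big(\Phi-2\sqrt{2z/r},\,z\big)+O(\theta).
\end{equation}
By a partition of unity we may assume that the symbol of $B$ has small support.

Apart from a constant and the factor $e^{i\lambda\theta y_1}$, the Dirichlet or Neumann trace of $Eg$ is an oscillatory integral operator from $\Phi$ to $y_1$. The mixed second derivative of its phase is $y_1/r-\Phi+O(\theta)$. Its amplitude is $1$ in the Dirichlet case and $y_1/r-\Phi+O(\theta)$ in the Neumann case. This quantity is bounded away from zero at the points of entry and exit. The corresponding parts of the trace are thus uniformly elliptic Fourier integral operators $T_{\rm in}$, $T_{\rm out}$. For $g$ in the range of $B$, use a microlocal parametrix to define $g'=-T_{\rm out}^{-1}T_{\rm in}g$. The lines of $g'$ leave $O$ where those of $g$ enter it. We may take $g,g'$ supported where $\Phi$ is bounded. Set
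\[
w=\chi_-(y_1)Eg+\chi_+(y_1)Eg',
\]
where $\chi_-$ falls from $1$ to $0$ near the midpoints of the chords which $O$ cuts from the incident lines, and $\chi_+$ rises from $0$ to $1$ near the midpoints of the chords of the reflected lines.

Integration by parts in $\Phi$ shows that $Eg$ and $Eg'$ are negligible, with their derivatives, away from their lines. This applies to the rest of $\partial O$, by strict convexity. It also applies outside $O$ on the strips which support $\chi_\pm'$, with rapid decay in $y_2$. So $w$ satisfies the equation and the boundary condition up to negligible errors. At infinity its incoming part is that of $Eg$, and its outgoing part is that of $Eg'$. Green's formula against an arbitrary $e_f$, together with \eqref{nontrap}, shows that $Sg-g'$ is negligible. Away from the edges the same construction applies without rescaling, with $\chi_\pm$ varying along the incident and reflected directions.

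(3) Let $g_\pm=\chi(D_\pm/C\delta)Sg$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. The complementary cutoff is a sum of pieces to which (1) applies and polynomially many pieces to which (2) applies, all with $|d|\gtrsim C\delta$. By unitarity, (1) and (2) also hold for $S^*$, and by \eqref{kappa} the map $\kappa$ changes depths by at most a bounded factor. If $C$ is large, $S^*$ therefore carries each piece to one whose pairing with $g$ is negligible.
\end{proof}

\subsection{The return operator}
Let $\mathcal H$ be the space of families $g=(g_O)$ of densities with $g_{O+c}=e^{-i\lambda c\cdot\omega}g_O$ for $c\in\Gamma$. It carries the $L^2$ norm over a set of representatives. Let $\Sigma$ be the compact set of pairs $(O,\ell)$, modulo $\Gamma$, such that the line $\ell$ meets $O$.

Fix a smooth decreasing function $\pi$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For each obstacle define the self-adjoint operators
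\[
R_O=1-\pi(D_+/\delta_*)-\pi(D_-/\delta_*),\qquad P_O=1-R_O^2,
\]
which select the lines that hit and that pass $O$. Then $\|R\|\le1$, and near either edge $R$ and $P$ agree microlocally with monotone functions of $D_\pm$ taking values in $[0,1]$. They do not enlarge wave front sets. Their commutators with $\Op(b)$ are $O(h/\delta_*)=O(h^{2/5})$ for fixed $b$. By Proposition \ref{prop:S}(1), up to negligible errors,
\begin{equation}\label{split}
SR=RS,\qquad S=P+SR^2.
\end{equation}

For each pair $O\ne O'$ at distance at most $L$, take a finite collection of symbols $b\ge0$ whose sum is $1$ near the lines which meet $O$ and then $O'$. We require them to be supported in small balls of lines which meet $O^{\eta/2}$ and then $(O')^{\eta/2}$. The size of the balls is a fixed constant, small enough for the arguments below. Let $O_1,\dots,O_k$ be the obstacles, in order, whose $\eta$-neighborhoods the central line of the ball meets between $O$ and $O'$. The number $k$ is bounded. Define $G$ on $\mathcal H$ by setting, for each representative $O'$,
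\begin{equation}\label{G}
(Gg)_{O'}=\sum_O\sum_bR_{O'}P_{O_k}\cdots P_{O_1}\Op(b)\,S_OR_O\,g_O.
\end{equation}

A line which meets $O^{2\eta}$ crosses $O^{3\eta}\setminus O^{2\eta}$ once on the way in and once on the way out. Let $g_O^-$ and $g_O^+$ be the densities of $u$ on these two segments, patched by a partition of unity.

\begin{proposition}\label{prop:G}
We have $\|G\|\le1+O(h^{2/5})$. The vector $v=(R_Og_O^-)$ satisfies $\|Gv-v\|\lesssim\mathcal E$, and $\|\Op(\chi)g^-\|\lesssim\|v\|+\mathcal E$ for a fixed cutoff $\chi$ equal to $1$ near $\Sigma$.
\end{proposition}

\begin{proof}
Let $\chi_0(x)$ fall from $1$ to $0$ across $O^{3\eta}\setminus O^{2\eta}$, and let $f$ be a unit density microlocalized near the lines which meet $O^\eta$. By Green's formula and \eqref{nontrap}, $h\langle[\Delta,\chi_0]u,e_f\rangle=O(\mathcal E)$. Since $e_f-Ef$ is outgoing, its wave front set lies on rays issuing from $O$. Thus $e_f=Ef$ microlocally on the entering segments, and likewise $e_f=ESf$ on the leaving segments. The pairing is the difference of the two fluxes, so $\langle g^-,f\rangle-\langle g^+,Sf\rangle=O(\mathcal E)$. By \eqref{split}, microlocally near these lines,
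\begin{equation}\label{inout}
g_O^+=S_Og_O^-+O(\mathcal E)=P_Og_O^-+S_OR_Ov_O+O(\mathcal E).
\end{equation}
Between consecutive obstacles the density does not change. Now start from $g_{O'}^-$ and apply \eqref{inout} backwards along a small ball of lines. The process ends within distance $L$, at an obstacle which these lines hit transversally, since $P$ is negligible there. This expresses $g^-_{O'}$, up to $O(\mathcal E)$, by the sum \eqref{G} applied to $v$ with the factor $R_{O'}$ omitted. Both assertions about $v$ follow.

To bound $G$ we compare it with an operator that has fixed symbols. Choose smooth functions $\chi_O=\sin\alpha_O$ on the space of lines, with $0\le\alpha_O\le\pi/2$, equal to $1$ near the lines meeting $O$ and supported on lines meeting $O^\eta$. On lines which meet $O^\eta$ before $(O')^\eta$, set
\[
c_{O'O}=\chi_O\chi_{O'}\prod\cos^2\alpha_{O''},
\]
where the product is over the obstacles in between. Elsewhere set $c_{O'O}=0$. Define $(Fg)_{O'}=\sum_O\Op(c_{O'O})g_O$. The sum is finite because the horizon is finite. We can factor $c_{O'O}=b_{O'O}b'_{O'O}$, where $b_{O'O}$ and $b'_{O'O}$ are $\chi_{O'}\prod\cos\alpha_{O''}$ and $\chi_O\prod\cos\alpha_{O''}$, each multiplied by a cutoff equal to $1$ on the support of $c_{O'O}$. Telescoping along a line gives $\sum_{O'}b_{O'O}^2\le1$ and $\sum_O(b'_{O'O})^2\le1$. The Cauchy--Schwarz and sharp G\r{a}rding inequalities then yield $\|F\|\le1+O(h)$.

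By the finite horizon again, $(PF)^{k_0}$ is negligible for some fixed $k_0$. Given $g$, let $w=\sum_{k<k_0}F(PF)^kSRg$, so that $w=F(Pw+RSg)$ up to a negligible error. When this sum is expanded, an obstacle lying between the endpoints contributes $\chi^2P+\cos^2\alpha=1-\chi^2R^2=P$, up to commutators of size $O(h^{2/5})$. Hence $Rw=Gg+O(h^{2/5}\|g\|)$. The self-adjoint matrix $\left(\begin{smallmatrix}P&R\\R&0\end{smallmatrix}\right)$ has commuting entries and eigenvalues $1$ and $-R^2$, so it is a contraction. Therefore
\[
\|Rw\|^2\le\|w\|^2+\|g\|^2-\|Pw+RSg\|^2\le(1+O(h))\|g\|^2.\qedhere
\]
\end{proof}

\section{Estimates along divergent fronts}\label{sec:fronts}
\subsection{Fronts}
A real function $\psi\in C^\infty(\RR)$ determines the family of lines $p=\psi'(\vp)$, which we call its graph. The focal point on the line with parameter $\vp$ is $x_\psi=\psi''\omega-\psi'\omega'$, and
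\[
x_\psi'=\sigma_\psi\,\omega,\qquad \sigma_\psi=\psi'''+\psi'.
\]
The function $\sigma_\psi$ is unchanged by translations of the plane, and it vanishes for a point source. We call $\psi$ a \emph{front} if $|\sigma_\psi^{(j)}|\le M_j$ for all $j\ge0$, where the constants $M_j$ are chosen below.

Fix $L_1$ much larger than $L$, $1$, and the diameters and radii of curvature of the obstacles. A front is \emph{incoming} at $(O,\vp_0)$ if the ray from $x_\psi(\vp_0)$ in the direction $\omega(\vp_0)$ starts outside $O^\eta$ and reaches $O^\eta$ within distance $L_1$. Once $M_0$ is chosen, we fix $\veps_0$ so small that, for $|\vp-\vp_0|\le3\veps_0$, each line of such a front which meets $O$ does so at a distance $\rho\in[\eta/2,2L_1]$ beyond its focal point. At an edge, $|\frac{d}{d\vp}d_\pm(\vp,\psi'(\vp))|=\rho$. So an incoming front crosses the edges uniformly transversally.

\begin{lemma}\label{lem:front}
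The $M_j$ can be chosen so that the tangent families $p=p_\pm(\vp)$ are graphs of fronts and the following holds. Let $\psi$ be incoming at $(O,\vp_0)$, and consider a closed subinterval of $|\vp-\vp_0|\le3\veps_0$ whose lines meet $O$, possibly tangentially at an endpoint. The reflected lines lie on the graph of a front $\psi^+$. Each has its focal point behind the point of reflection, at a distance less than the radius of curvature there. The incident and reflected directions satisfy $|d\vp/d\vp^+|\le1-c_1$, where $c_1>0$ depends only on $M$.
\end{lemma}

\begin{proof}
Parametrize $\partial O$ by its tangent angle $\alpha$, with velocity $r(\alpha)\omega(\alpha)$. Write $\vp=\alpha+\vartheta$ and $\vp^+=\alpha-\vartheta$, with $0\le\vartheta\le\pi$. Let $\rho$ and $\rho^+$ be the distances from the two focal points to the point of reflection. Differentiating the focal points gives
\[
\rho\,d\vp=-r\sin\vartheta\,d\alpha,\qquad \rho^+d\vp^+=r\sin\vartheta\,d\alpha,
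\]
\[
\sigma\,d\vp=r\cos\vartheta\,d\alpha-d\rho,\qquad \sigma^+d\vp^+=r\cos\vartheta\,d\alpha-d\rho^+.
\]
Since $\vp+\vp^+=2\alpha$, we find with $\beta=r\sin\vartheta/(2\rho+r\sin\vartheta)\in[0,1-c_1]$ that
\[
\frac{d\vp}{d\vp^+}=-\beta,\qquad \frac{d\alpha}{d\vp^+}=\frac{1-\beta}2,\qquad \rho^+=\beta\rho.
\]
These equations are smooth in $\vp^+$ up to $\vartheta=0,\pi$. As $\partial(\beta\rho)/\partial\rho=\beta^2$, they give $\sigma^+=-\beta^3\sigma+f(\alpha,\vartheta,\rho)$ with $f$ smooth. Differentiating in $\vp^+$,
\[
|(\sigma^+)^{(j)}|\le(1-c_1)M_j+C_j(M_0,\dots,M_{j-1})\le(1-c_1/2)M_j
\]
if $M_j$ is large enough in terms of its predecessors.

It remains to extend $\sigma^+$ past an endpoint, say $0$. We use the Borel series $\sum_j(\sigma^+)^{(j)}(0)\,t^j\chi_j(t/t_j)/j!$. Take the cutoff $\chi_j$ to vary so slowly on a logarithmic scale that the $j$th derivative of the $j$th term is at most $(1+c_1/8)|(\sigma^+)^{(j)}(0)|$. Given $M_j$, take $t_j$ so small that this term contributes at most $2^{-j}$ to each derivative of lower order. Then take $M_{j+1}$ so large that the terms already chosen contribute at most $c_1M_{j+1}/8$ at order $j+1$. If all $M_j$ are large, the extension satisfies the bounds $M_j$.
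\end{proof}

\subsection{Transport of amplitudes}
Let $0<s<1/5$, to be fixed in \eqref{schoice}. We use two facts about $\dot H^s(\RR)$:
\begin{align}
\|a\|_{L^2(I)}&\lesssim|I|^s\|a\|_{\dot H^s}&&\text{for intervals }I,\label{sob}\\
\|fa\|_{\dot H^s}&\le(1+Cs^2)\|a\|_{\dot H^s}&&\text{for monotone }f:\RR\to[0,1].\label{cut}
\end{align}
The first follows from Sobolev embedding and H\"older's inequality. In the second, $C$ is absolute. To prove it, we may by averaging assume that $f$ is the indicator of a half line, and write $\Pi$ for multiplication by $f$. By the power weight estimate for the Hilbert transform, $|D|^z\Pi|D|^{-z}$ is a holomorphic family of bounded operators on $L^2$ for $|\operatorname{Re}z|<1/2$. These operators are idempotent. The one with $z=s$ therefore equals $\Pi+sB+O(s^2)$ with $\Pi B\Pi=(1-\Pi)B(1-\Pi)=0$. An off-diagonal perturbation of size $s$ changes the norm of $\Pi$ by $O(s^2)$, which proves \eqref{cut}.

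\begin{lemma}\label{lem:transport}
Let $T$ be a compactly microlocalized Fourier integral operator on $\RR$, associated with a symplectic map $\kappa$, whose principal symbol has modulus at most $1$. Let $X=\xi-\psi'(x)$ and $Y=\xi-\psi_1'(x)$. Suppose that near the microsupport of $T$ we have $Y\circ\kappa=mX$, with $m$ smooth and $|m|\le\bar m$. If $T(e^{i\lambda\psi}a)=e^{i\lambda\psi_1}a_1$, then for small $h$
\begin{equation}\label{LY}
\|a_1\|_{\dot H^s}\le(1+s^2)\,\bar m^s\|a\|_{\dot H^s}+CA^s\|a\|.
\end{equation}
Here $A$ is bounded by a polynomial in finitely many derivative bounds for $T$, $\psi$, $\psi_1$, and $m$.
\end{lemma}

\begin{proof}
Egorov's theorem gives $\Op(Y)T=T\Op(m)\Op(X)+hB$ with $\|B\|\le A$. Hence $\|a_1\|\le(1+o(1))\|a\|$ and $\|a_1'\|\le(\bar m+o(1))\|a'\|+A\|a\|$. Square the second inequality, using $(x+y)^2\le(1+s)x^2+2y^2/s$, and interpolate with the first. This yields
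\[
\|a_1\|_{\dot H^s}^2\le(1+o(1))\int\big((1+s)\bar m^2\xi^2+2A^2/s\big)^s|\hat a(\xi)|^2\,d\xi,
\]
and \eqref{LY} follows from the subadditivity of $t\mapsto t^s$.
\end{proof}

A factor $m$ exists whenever $\kappa$ maps the graph of $\psi'$ into that of $\psi_1'$. Since $\kappa$ preserves area, on the graph it is given by
\begin{equation}\label{m}
|m|=|dx/dx_1|,
\end{equation}
where $x\mapsto x_1$ is the map induced between the two graphs. It also exists where $X\ne0$.

For a density supported in a short arc, write $\|g\|_\psi=\|e^{-i\lambda\psi}g\|_{\dot H^s}$. Supports are understood up to negligible errors. By \eqref{sob}, this norm dominates $\|g\|$. A \emph{bump of radius $\varrho$} is a symbol supported in a ball of radius $\varrho$, with $|\partial^\alpha b|\le C_\alpha\varrho^{-|\alpha|}$ for fixed $C_\alpha$.

\begin{lemma}\label{lem:bump}
Let $\psi$ be a front, $g$ a density supported in a short arc, and $b$ a bump of radius $\varrho\ll\veps_0$ centered at a line $\ell$. For small $h$ we have $\|\Op(b)g\|_{\tilde\psi}\lesssim\|g\|_\psi$, with a constant independent of $\varrho$. Here either $\tilde\psi=\psi$ and its graph passes within $C\varrho$ of $\ell$, or $\tilde\psi$ is a point source, which may be placed anywhere on a bounded part of $\ell$.
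\end{lemma}

\begin{proof}
If $|X|\ge\varrho$ on the doubled ball, use the point source, for which $|Y|\lesssim\varrho$ there. Otherwise keep $\psi$. In both cases $|m|\lesssim1$, and the first order term of the symbolic calculus gives $A\lesssim\varrho^{-1}$. By \eqref{cut} we may first cut the amplitude off to an interval of length $C\varrho$. Now apply \eqref{LY} and \eqref{sob}.
\end{proof}

Near a transversal crossing of an edge we also use the \emph{depth representation}. This is the semiclassical Fourier transform of $\exp(-i\lambda\int p_\pm)g$, in which $D_\pm$ becomes multiplication by $d$. Locally the graph of $\psi'$ is a graph over $d$. A density microlocalized in a small ball near the crossing thus takes the form $e^{i\lambda\check\psi(d)}\check a(d)$, and Lemma \ref{lem:transport} gives $\|\check a\|_{\dot H^s}\approx\|g\|_\psi$. By \eqref{cut}, $R$ and $P$ are bounded for $\|\cdot\|_\psi$ on such densities.

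\subsection{A bound for one collision}
An \emph{atom} is an element of $\mathcal H$ of one of two kinds:
\begin{enumerate}
\item[(i)] it has one nonzero component modulo $\Gamma$, and this satisfies $\|g_O\|_\psi\le1$ and is supported in $|\vp-\vp_0|\le\veps_0$, for a front $\psi$ incoming at $(O,\vp_0)$;
\item[(ii)] it satisfies $\|g\|\le h^{1/5}$.
\end{enumerate}
Let $\|g\|_*$ be the infimum of $\sum|c_i|$ over representations $g=\sum c_ig_i$ by atoms. Then
\begin{equation}\label{compare}
\|g\|\lesssim\|g\|_*\le h^{-\frac15}\|g\|.
\end{equation}
Write $\lm T$ for the upper limit as $h\to0$ of the operator norm of $T$ for $\|\cdot\|_*$. By \eqref{compare}, $\lm T=0$ if $\|T\|=O(h^{2/5})$. The range of $G$ is microlocalized in $\Sigma$, so cutting it into small balls and using point sources gives $\|Gg\|_*\lesssim h^{-s}\|g\|$. Thus $G$ maps atoms of the second kind to vectors of norm $o(1)$, and only atoms of the first kind need be considered below.

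\begin{proposition}\label{prop:crude}
We have $\lm G\lesssim1$. If $b$ is a bump of any radius $\varrho\ll\veps_0$ supported in $\{d\le\delta_1\}$, where $\delta_1>0$, then $\lm{G\Op(b)}\lesssim\delta_1^{s/2}$. The same bounds hold for each term in \eqref{G}.
\end{proposition}

\begin{proof}
By a partition of unity and Lemma \ref{lem:bump}, we may assume that $g$ is microlocalized in a small ball near $\Sigma$, that $\|g\|_\psi\le1$, and that $\psi$ is an incoming front whose graph passes near this ball.

\emph{The reflection.} We write $SRg$ as a sum of \emph{outgoing pieces}. Such a piece is supported in a short arc and is measured in $\|\cdot\|_{\psi^+}$, where $\psi^+$ is a reflected front or a tangent family. If the ball is away from the edges, Proposition \ref{prop:S}(2) and Lemmas \ref{lem:front} and \ref{lem:transport} give one piece of bounded norm.

Otherwise the graph crosses an edge at some angle $\vp_0$, and we use the depth representation. Decompose $R$ into a central cutoff to $|d|\lesssim\delta_*$ and dyadic cutoffs $\chi_\delta$ to $d\approx\delta$, with $\delta_*\lesssim\delta\ll1$. We will use the following consequence of Proposition \ref{prop:S}(3). If $f$ has spectrum in $|d|\lesssim\delta$, then $Sf$ is a sum of outgoing pieces for the tangent families, with norms totaling at most
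\begin{equation}\label{tangent}
C(\delta/h)^s\|f\|.
\end{equation}
By \eqref{sob} the central part has $L^2$ norm $O(\delta_*^s)$. It therefore contributes $O((\delta_*^2/h)^s)=O(h^{s/5})$.

For a dyadic part, put $\theta=\delta^{1/2}$ and split $\check a=\check a_{\rm lo}+\check a_{\rm hi}$ at frequency $\theta/h$. Since $\|\chi_\delta\check a_{\rm hi}\|\lesssim(h/\theta)^s$, the bound \eqref{tangent} shows that the high frequencies contribute $O((\delta/\theta)^s)=O(\theta^s)$.

On the support of $\chi_\delta$ the graph has $|\vp-\vp_0|\lesssim\delta$. So $e^{i\lambda\check\psi}\chi_\delta\check a_{\rm lo}$ is $\tilde h$-microlocalized in a set $\{|\Phi|\lesssim1,\ z\approx1\}$, in the variables of Proposition \ref{prop:S}(2). By \eqref{cut}, its amplitude has $\dot H^s$ norm $O(\theta^{2s})$ after the unitary rescaling $d=\theta^2z$. The rescaled incident graph gives $\Phi$ as a function of $z$, with bounded derivatives. The rescaled reflected graph gives $z$ as a function of $\Phi$, also with bounded derivatives. Indeed, the focal point of the grazing ray lies on $\partial O$, so $p_\pm-(\psi^+)'$ vanishes to second order at $\vp_0$. Apply Lemma \ref{lem:transport} with parameter $\tilde h$, from the variable $z$ to the variable $\Phi$. The resulting amplitude has norm $O(\theta^{2s})$, and undoing the scaling $\vp=\vp_0+\theta\Phi$ multiplies this by $\theta^{-s}$.

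Each dyadic part thus contributes $O(\delta^{s/2})$. The sum over $\delta$ is bounded. It is $O(\delta_1^{s/2})+o(1)$ if $g$ is microlocalized in $\{d\le\delta_1\}$.

\emph{The flight.} Apply the factor $\Op(b)$ of a term in \eqref{G} to an outgoing piece. By Lemma \ref{lem:bump}, either the graph of $\psi^+$ passes near the support of $b$, or we may replace $\psi^+$ by a point source in $O^\eta$. In both cases the focal point precedes the exit of the line from $O^{2\eta}$, by a bounded distance. The front is therefore incoming at $O'$, and it is transversal to the edges of $O_1,\dots,O_k,O'$ near the support of $b$. The remaining factors $P_{O_i}$ and $R_{O'}$ are then bounded, and the result is a bounded multiple of an atom.
\end{proof}

\subsection{Decay for states which start in a small ball}
The constant in Proposition \ref{prop:crude} may be large. A state which starts in a very small ball, however, follows essentially one itinerary, and along it we can keep track of the leading constants.

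\begin{proposition}\label{prop:decay}
If $s$ is sufficiently small, there are $c_0,C_0>0$ such that for all large $n$ and every bump $b$ of radius $\veps=e^{-C_0n}$,
\[
\lm{G^n\Op(b)}\lesssim e^{-c_0n}.
\]
\end{proposition}

\begin{proof}
Let $\tau=e^{-C_1n}$, where $1\ll C_1\ll C_0$ will be chosen after $s$. We may assume that $b$ is supported near $\Sigma$. Let $g_0$ be the image of an atom under $\Op(b)$. By Lemma \ref{lem:bump}, $\|g_0\|_{\psi_0}\lesssim1$ for a front $\psi_0$ incoming at an obstacle $O^{(0)}$, whose graph contains a line $\ell_0$ within $C\veps$ of the center of $b$. Terms which tend to zero with $h$, for fixed $n$, are omitted from the estimates below.

We follow $\ell_0$, treating shallow obstacles as transparent. Given $(O^{(j)},\ell_j)$, let $d_j$ be the minimum of $1$ and the depth of $\ell_j$ in $O^{(j)}$. Stop, and put $J=j$, if $d_0\cdots d_j<\tau$ or $j=n-1$. Otherwise $d_j\ge\tau$. In that case let $\ell_{j+1}$ be the reflection of $\ell_j$, and let $O^{(j+1)}$ be the first later obstacle in which $\ell_{j+1}$ has depth at least $\tau$. Let $g_{j+1}$ be the sum of the terms of $Gg_j$ which describe the flight from $O^{(j)}$ to $O^{(j+1)}$.

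By \eqref{kappa}, reflection has Lipschitz constant $O(d_j^{-1/2})$ near $\ell_j$. So for $j\le J$, the state $g_j$ is microlocalized within distance $C^{j+1}\tau^{-1/2}\veps\le\veps^{1/2}$ of $\ell_j$, and $\veps^{1/2}\ll\tau$. We have
\begin{equation}\label{branches}
G^ng_0=G^{n-J}g_J+\sum_{j<J}G^{n-j-1}(Gg_j-g_{j+1}).
\end{equation}

\emph{Shallow collisions.} The terms of $Gg_j$ which end beyond $O^{(j+1)}$ contain the factor $P_{O^{(j+1)}}$ and are negligible. Those which end earlier are microlocalized in boundedly many small balls in $\{d\le2\tau\}$. At least one more factor $G$ acts on them in \eqref{branches}. By Proposition \ref{prop:crude}, the sum in \eqref{branches} therefore has $*$-norm at most $nC^n\tau^{s/2}$. The same proposition gives $\|g_{j+1}\|_*\le Cd_j^{s/2}\|g_j\|_*$. If $d_0\cdots d_J<\tau$, it follows that
\[
\|G^{n-J}g_J\|_*\le C^n(\tau+\veps^{1/2})^{s/2}.
\]
Both bounds are $O(e^{-n})$ if $C_1$ is large in terms of $s$.

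\emph{The main branch.} It remains to treat the case $J=n-1$. Let $\psi_{j+1}$ be the reflection of $\psi_j$ given by Lemma \ref{lem:front}. Its graph contains $\ell_{j+1}$, and it is incoming at $O^{(j+1)}$. We claim that
\begin{equation}\label{step}
\|g_{j+1}\|_{\psi_{j+1}}\le e^{-c_0}\|g_j\|_{\psi_j},\qquad j<J.
\end{equation}
On these states the factors $R$ in \eqref{G} act as the identity, and the symbols $b$ sum to one. Thus $g_{j+1}$ is obtained from $g_j$ by applying $S$ and then boundedly many factors $P$. A factor $P$ acts as the identity unless $\ell_{j+1}$ is within $\tau$ of an edge of the corresponding obstacle. In that case we write it as the passage to the depth representation, multiplication by a monotone function, and the passage back.

We apply Lemma \ref{lem:transport} to $S$ and to these changes of representation. Each is first cut off to a ball of radius $\tau^{C'}$ about $\ell_j$ or $\ell_{j+1}$, where $C'$ is a large constant. By Proposition \ref{prop:S}(2), all derivative bounds are fixed powers of $\tau^{-1}$. Hence $A\le\tau^{-C}$, and if $C'$ is large, $m$ differs by $O(\tau)$ from its value at the center. The amplitudes are supported in intervals of length $O(\veps^{1/2})$. By \eqref{sob}, the last term in \eqref{LY} is at most $C(\tau^{-C}\veps^{1/2})^s\|a\|_{\dot H^s}$. If $C_0\gg C_1$, this coefficient tends to zero as $n\to\infty$.

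By \eqref{m} and Lemma \ref{lem:front}, the central value of $|m|$ for $S$ is at most $1-c_1$. The central values for the passage to the depth representation and back are reciprocal, and both are comparable to $1$. The multiplications are controlled by \eqref{cut}. Altogether, the ratio of the two norms in \eqref{step} is at most
\[
(1-c_1)^s(1+C_2s^2)+o(1)\qquad\text{as }n\to\infty,
\]
where $c_1$ and $C_2$ do not depend on $s$. We now fix $s$ so small that
\begin{equation}\label{schoice}
(1-c_1)^s(1+C_2s^2)<1.
\end{equation}
This proves \eqref{step} for large $n$, with some $0<c_0<1$. It follows that $\|Gg_{n-1}\|_*\lesssim\|g_{n-1}\|_*\lesssim e^{-c_0n}$.
\end{proof}

\section{Delocalization and entropy}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:tubes}}
Put $\gamma=c_0/(4C_0)$, and choose $n$ so that $e^{-C_0n}\approx\veps$. Let $Z'\subset\Sigma$ consist of the pairs $(O,\ell)$ for which the entering segment of $\ell$ in $O^{3\eta}\setminus O^{2\eta}$, lifted to phase space, meets $Z$. Each tube contributes a subset of boundedly many balls of radius $\veps$. Take a partition of unity by bumps of radius $e^{-C_0n}$, and let $q$ be the sum of those which meet $Z'$. Then $0\le q\le1$, $q=1$ on $Z'$, and $q$ has $O(e^{c_0n/4})$ terms. By the sharp G\r{a}rding inequality there is a self-adjoint $Q=\Op(q)+O(h)$ with $0\le Q\le1$. Define
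\[
B(\zeta)=G^n\big(Q+\zeta(1-Q)\big)=(1-\zeta)G^nQ+\zeta G^n,\qquad N=\lceil\log(1/h)\rceil.
\]
Here $n$ is large but fixed, and $h\to0$.

For $|\zeta|\le1$ the operator $Q+\zeta(1-Q)$ is a contraction. By Proposition \ref{prop:G},
\begin{equation}\label{outer}
\|B(\zeta)^k\|\le(1+O(h^{2/5}))^{nN}=1+o(1),\qquad |\zeta|\le1,\quad k\le N.
\end{equation}
Propositions \ref{prop:decay} and \ref{prop:crude} give $\lm{G^nQ}\le e^{-c_0n/2}$ and $\lm{G^n}\le C^n$. So there is a constant $C_3$, independent of $n$, such that $B(\zeta)$ has $*$-norm at most $e^{-c_0n/3}$ when $|\zeta|\le e^{-C_3n}$ and $h$ is small. By \eqref{compare},
\begin{equation}\label{inner}
\|B(\zeta)^N\|\le Ch^{-\frac15}e^{-c_0nN/3}\le e^{-c_0nN/4},\qquad |\zeta|\le e^{-C_3n}.
\end{equation}
The three circles theorem, applied between \eqref{outer} and \eqref{inner}, yields
\[
\|B(e^{-t})^N\|\le(1+o(1))\exp\Big(-\frac{c_0tN}{4C_3}\Big),\qquad 0\le t\le C_3n.
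\]
Take $t=C_4/N$ with $C_4=8C_3/c_0$. The right side is then less than $1/4$, and $C_4$ does not depend on $n$.

Now let $v$ be the vector of Proposition \ref{prop:G}. Then
\[
\|B(e^{-t})v-v\|\le(1+o(1))\big(t\|(1-Q)v\|+n\|Gv-v\|\big).
\]
Telescoping $B(e^{-t})^Nv-v$ and using \eqref{outer}, we obtain
\begin{equation}\label{final}
\tfrac34\|v\|\le2C_4\|(1-Q)v\|+CnN\mathcal E.
\end{equation}
The last term tends to zero by \eqref{quasi}.

Pass to a subsequence along which $g^-$ has a defect measure $\nu$. Every point of $S^*M$ over the interior reaches an obstacle along a free segment of length at most $L$. Since $\mu$ has mass one by \eqref{collar}, we get $\nu(\Sigma)\gtrsim1$. By Proposition \ref{prop:G}, $\liminf\|v\|\gtrsim1$. On the other hand, $R$ is a contraction which is microlocalized in $\Sigma$ and commutes with $Q$ up to $o(1)$. Hence
\[
\limsup\|(1-Q)v\|^2\le\int_\Sigma(1-q)^2\,d\nu\le\nu(\Sigma\setminus Z')\lesssim\mu(S^*M\setminus Z).
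\]
The last inequality holds because the entering segments of the lines in $\Sigma\setminus Z'$ avoid $Z$. Together with \eqref{final}, this gives $\mu(S^*M\setminus Z)\ge c$, with $c$ independent of $\veps$, $Z$, and $\mu$.\qed

\subsection{Proofs of Theorems \ref{thm:entropy} and \ref{thm:obs}}\label{ss:entropy}
These use the invariance of $\mu$ under the billiard flow, which is standard (see \cite{GL} for Dirichlet conditions). For either boundary condition it can be read off from \eqref{inout}. Indeed, by the theorem of Melrose \cite{Me} and Taylor \cite{Ta}, singularities pass straight through diffractive points. So $S$ moves wave front sets by the continuous map which equals $\kappa$ on $\{d>0\}$ and the identity elsewhere. Being unitary, it transports defect measures by the same map.

Let $T$ be the return map on transversal collisions. The return times are bounded above and below, and $\mu$ is the suspension of a $T$-invariant probability measure $\bar\nu$. Cut the boundaries of the obstacles periodically into short arcs. Let $\mathcal A$ be the finite partition which records the arcs containing a collision and the next one, as a pair in the plane modulo $\Gamma$. Put $\mathcal A_n=\bigvee_{|i|\le n}T^{-i}\mathcal A$. The next lemma is a familiar form of hyperbolicity \cite{CM}. We include a proof because $\bar\nu$ may charge orbits with tangencies.

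\begin{lemma}\label{lem:cyl}
The outgoing lines of two collisions in the same element of $\mathcal A_n$ are within $Ce^{-cn}$ of each other.
\end{lemma}

\begin{proof}
Let $x_i,x_i'$ be the collision points of the two orbits, and $\omega_i,\omega_i'$ their outgoing directions. Then $\omega_i-\omega_{i-1}=a_i\mathbf n(x_i)$, where $\mathbf n$ is the outer normal of the obstacle and $a_i>0$. Define $a_i'$ similarly, and set
\[
y_i=x_i-x_i',\qquad e_i=\omega_i-\omega_i',\qquad W_i=|e_i|^2+(a_i+a_i')|y_i|^2.
\]
Strict convexity gives $\langle e_i-e_{i-1},y_i\rangle\gtrsim(a_i+a_i')|y_i|^2$. The lower bound on the lengths of flights gives $\langle e_i,y_{i+1}-y_i\rangle\gtrsim|e_i|^2$. Summing,
\[
\sum_{|i|<k}W_i\lesssim\langle e_k,y_k\rangle-\langle e_{-k},y_{-k}\rangle,\qquad k\le n.
\]
On a short arc, $|y_i|$ is comparable to the angle between the tangents at $x_i$ and $x_i'$, so $|y_i|\lesssim a_i+a_i'+|e_i|$. Thus $|y_i\wedge\omega_i|\lesssim(a_i+|y_i|)|y_i|\lesssim W_i^{1/2}$. Since $\langle e_i,\omega_i\rangle=|e_i|^2/2$, it follows that $|\langle e_i,y_i\rangle|\lesssim W_i$. Hence $\sum_{|i|<k}W_i\lesssim W_k+W_{-k}$, and these sums grow geometrically in $k$. The $W_i$ are bounded, so $W_0\lesssim e^{-cn}$. Finally, the distance between the two lines is $O(|e_0|+|y_0\wedge\omega_0|)=O(W_0^{1/2})$.
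\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Lemma \ref{lem:cyl}, the flights which start in one element of $\mathcal A_n$ lie in boundedly many $\veps_n$-tubes, where $\veps_n=Ce^{-cn}$. At most $\veps_n^{-\gamma/2}$ elements have $\bar\nu$-measure at least $\veps_n^{\gamma/2}$. By Theorem \ref{thm:tubes}, for large $n$ the remaining elements have total measure bounded below by a constant. Therefore
\[
H_{\bar\nu}(\mathcal A_n)\gtrsim\log(1/\veps_n)\gtrsim n.
\]
The entropy of $T$ is thus bounded below by a positive constant depending only on $M$, and by Abramov's formula so is that of the flow.

Lemma \ref{lem:cyl} also shows that a periodic orbit is determined by its itinerary, so there are only countably many. Any finite union of them lies in a bounded number of $\veps$-tubes for every $\veps$, and so has measure at most $1-c$. The same then holds for the union of all of them.
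\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
If the estimate failed, there would be a sequence satisfying \eqref{quasi} with $\|u_j\|_{L^2(U)}\to0$. A corresponding measure $\mu$ vanishes over $U$. By invariance it is carried by the union $K$ of the orbits which avoid $U$. A set of $k$ flights in $K$ with $\veps$-separated lines contains $\gtrsim k/\veps$ points which are $c\veps$-separated. The hypothesis on the dimension therefore implies that $K$ is covered by at most $\veps^{-\gamma}$ $\veps$-tubes for a sequence $\veps\to0$. This contradicts Theorem \ref{thm:tubes}.
\end{proof}

\end{document}
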